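# An angle criterion for the gluing of Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the gluings of finitely many compact Alexandrov spaces along their boundaries that produce Alexandrov spaces. The gluing must preserve lengths and create no shortcuts or pinch points, and the dihedral angles must sum to at most $2\pi$ (at most $\pi$ on the boundary) at $\mathcal H^{n-2}$-almost every point. No curvature condition is imposed on the glued tangent cones. This extends the angle criterion for polyhedra and surfaces to arbitrary Alexandrov pieces in all dimensions, and it implies the Gluing Conjecture studied by Ge and Li.

## 1. Introduction

Write $\mathrm{Alex}^n(\kappa)$ for the class of $n$-dimensional Alexandrov spaces with curvature $\ge\kappa$, where $n\ge2$. The basic gluing result in this class extends Perelman's doubling theorem.

**Theorem 1.1** ([P1]). *Two spaces in $\mathrm{Alex}^n(\kappa)$, glued by an intrinsic isometry of their boundaries, form a space in $\mathrm{Alex}^n(\kappa)$.*

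Mitsuishi [M] treated self-gluing and gluing along extremal parts of the boundary. For polyhedra of constant curvature much more is known: many pieces may meet at a point, and the curvature is decided by the angles around the faces of codimension two [BGP]. Ge and Li [GL] gave such a criterion for general pieces of dimension two. We prove one in every dimension.

### 1.1. Notion of gluing

Let $X$ be a finite disjoint union of spaces in $\mathrm{Alex}^n(\kappa)$. An equivalence relation on $\partial X$ defines a quotient length space $Y$, assumed connected, and a projection $f:X\to Y$. Let $F_X^\circ$ be the interior in $\partial X$ of the set of unglued points, and put $\partial Y=\overline{f(F_X^\circ)}$.

The *tangent cone condition* requires the following at each $y\in Y$. Every sequence of rescalings of $f$ subconverges to a map $f_\infty$ from $\coprod_{f(x)=y}T_xX$ onto $T_yY$, and $T_yY$ is a metric cone in $\mathrm{Alex}^n(0)$. (Surjectivity is part of the description of $f_\infty$ in [GL, §1.3]. By [GL, Lemma 1.5], $T_yY$ is such a cone once it is Alexandrov.)

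The Gluing Conjecture [L], [GL] says that a length-preserving gluing with this property is an Alexandrov space. The main result of [GL, Theorem 1.7] proves it when, for every $\epsilon>0$, the points of $\partial X\setminus F_X^\circ$ that are not $(n-1,\epsilon)$-strained form a discrete set.

### 1.2. Conditions on the gluing

A *wedge* is the product of $\mathbb R^{n-2}$ with a plane sector of angle $\alpha\le\pi$. It is *sharp* if $\alpha<\pi$. Outside a set of dimension at most $n-3$, the tangent cone at $x\in\partial X$ is a wedge [BGP]. Its angle $\alpha(x)$ is the *dihedral angle* at $x$. Consider four conditions.

* **(G1) Path isometry.** $f$ preserves the lengths of paths.
* **(G2) No shortcuts.** Each fiber $f^{-1}(y)$ is finite, and there is $C(y)$ with $f^{-1}(B_r(y))\subset B_{C(y)r}(f^{-1}(y))$ for all small $r$.
* **(G3) No pinching.** If a fiber is split into nonempty parts $I,J$, then $\mathcal H^{n-1}\big(f(B_r(I))\cap f(B_r(J))\big)>0$ for all $r>0$.
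* **(G4) Angles.** For $\mathcal H^{n-2}$-almost every $y\in f(\partial X)$, the sum $\sum_{f(x)=y}\alpha(x)$ is at most $2\pi$, and at most $\pi$ if $y\in\partial Y$.

Conditions (G2) and (G3) are bi-Lipschitz invariant. For example, they hold whenever the gluing is bi-Lipschitz equivalent to a gluing of simplices along facets.

### 1.3. Main results

**Theorem 1.2** (Angle criterion). *If $X$ is compact, then $Y\in\mathrm{Alex}^n(\kappa)$ if and only if (G1)–(G4) hold. For noncompact $X$ these conditions remain sufficient, provided $Y$ is complete.*

The tangent cone condition poses an $(n-1)$-dimensional gluing problem at every point. Theorem 1.2 replaces its curvature requirement by a numerical inequality, which need not be checked on a set of zero $\mathcal H^{n-2}$-measure.

**Corollary 1.3** (Gluing Conjecture). *Suppose that $\inf_{x,\,r<1}r^{-n}\mathrm{Vol}\,B_r(x)>0$ in $X$ and that $Y$ is complete. Then (G1) and the tangent cone condition imply $Y\in\mathrm{Alex}^n(\kappa)$.*

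*Remark.* Condition (G2) is necessary, and it follows from the surjectivity of $f_\infty$ in the conjecture. We do not know whether it follows from the other three conditions when the fibers are finite.

### 1.4. Convention and notation

1. $\theta(x)$ is the volume density at $x$, and $\Theta(y)=\sum_{f(x)=y}\theta(x)$. At a wedge point, $\theta=\alpha/2\pi$.
2. The *spine* of a cone is its maximal Euclidean factor, that is, its set of apexes.
3. $d_A$ is the distance from $A$, and $X^\circ=X\setminus\partial X$.
4. "Locally Alexandrov" means locally of dimension $n$ and curvature $\ge\kappa$, with $\kappa=0$ in blow-up limits.
5. $C,c>0$ do not depend on the scale or on the function being estimated. $C_0$ may depend on that function. We pass to subsequences without comment.

## 2. Outline of the Proof

We need a class of maps that is closed under blow-up. A *presentation* is a 1-Lipschitz surjection $f:X\to Y$ onto a length space with the following property: for $x\in X^\circ$ and $r=d(x,\partial X)$, we have $f^{-1}(B_r(f(x)))=B_r(x)$, and $f$ is an injective local isometry on this ball. Gluing maps are presentations, and presentations preserve volume.

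**Definition 2.1.** Let $O\subset Y$ be open. A relatively closed set $A\subset O\cap f(\partial X)$ is a *seam* if the following hold.

* **(S1)** There are Lipschitz maps $x_1,\dots,x_m:A\to\partial X$ listing the fibers without repetition, and $f^{-1}(B_r(a))\subset\bigcup_iB_{Cr}(x_i(a))$ for all $a\in A$ and $r<1/C$.
* **(S2)** $U=O\setminus A$ is locally Alexandrov without boundary. Locally in $O$, distances between points of $U$ are infima of lengths of paths in $U$.
* **(S3)** $\sup_A\theta(x_1(a))<1/2$, and $\Theta\le1$ at $\mathcal H^{n-2}$-almost every point of $A$.

Under (S1), the preimage of a small ball about $a\in A$ splits into *sheets* $X_1,\dots,X_m$.

**Theorem 2.2** (Removal of seams). *If $A$ is a seam in $O$, then $O$ is locally Alexandrov.*

Section 3 reduces this to a gradient bound for solutions of $\Delta u=\lambda^2u$. Section 4 identifies the blow-ups at a generic point of $A$. Section 5 shows that almost all geodesics in an open cone of transversal directions avoid $A$. Section 6 uses them to control the boundary term in Bochner's inequality, which gives the gradient bound. Section 7 deduces the main results.

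Removing a singular set through gradient bounds, with the refined Kato inequality in high codimension, is a known method for Ricci bounds [DWWW], [HS], [AS]. In codimension two we use the sectional curvature bound.

We rely on the following facts.

**(F1)** Locally Alexandrov sets have convex Alexandrov neighborhoods, of uniform size under noncollapsing [LN]. Boundaries converge to the boundary under noncollapsed convergence, by Perelman's stability theorem [K]. Almost every geodesic misses a given closed $\mathcal H^{n-1}$-null set. A geodesic ending at a definite distance from $\partial X$ has distance at least $ct$ from $\partial X$ at time $t$, by the concavity of the distance to the boundary.

**(F2)** If a geodesic $[pq]$ lies in a locally Alexandrov open set $U$, then $d_p$ satisfies Hessian comparison at $q$ in the barrier sense [P2]. If this holds for almost every $q$ in an open $V\subset U$, then comparison holds along all geodesics in $V$. Indeed, $d_p$ is locally the distance from a closed set plus a constant, hence semiconcave. The bound therefore holds along almost every short geodesic, and then along all by approximation.

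**(F3)** Along almost every ray of a distance function, volume has a density whose logarithmic derivative is the absolutely continuous part of the Laplacian [CM].

**(F4)** Alexandrov spaces are RCD spaces [P3], [ZZ]. Solutions of $\Delta u=\lambda^2u$ satisfy the interior gradient estimate in terms of $\operatorname{osc}u$ and $\sup|\Delta u|$ [J]. They have an $L^2_{loc}$ Hessian with trace $\Delta u$ [G], [H], which computes second derivatives along almost every geodesic [GT], and
$$\tfrac12\Delta|\nabla u|^2\ge|\mathrm{Hess}\,u|^2-C|\nabla u|^2.\tag{2.1}$$
Gradients of convergent functions with bounded Laplacians converge strongly on interior sets [AH]. If $\rho$ is Lipschitz and $\mu$-concave, and $\varphi\ge0$ is Lipschitz with compact support, then
$$\int\varphi\,\mathrm{Hess}\,u(\nabla u,\nabla\rho)+\int\langle\nabla u,\nabla\rho\rangle\operatorname{div}(\varphi\nabla u)\ge-\mu\int\varphi|\nabla u|^2.\tag{2.2}$$
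This is the distributional Hessian bound; compare [BG]. It follows from Bochner's inequality for the measure $e^{N\rho}\mathrm{Vol}$, tested with $\varphi e^{-N\rho}$, on dividing by $N\to\infty$.

**(F5)** Identifying points of an open subset of $\partial X$ by a continuous length-preserving involution gives a space that is locally Alexandrov near their images. This is the local form of Theorem 1.1; see [P1] and [GL, Theorem 1.10 and §3].

## 3. Globalization from Gradient Bounds

In this section $A$ satisfies (S1) and (S2), and embeds bi-Lipschitz in $\mathbb R^l$ with $l\le n-2$. For $a\in A$ and small $s\le r$,
$$\mathrm{Vol}\big(B_r(a)\cap\{d_A<s\}\big)\le Cs^{n-l}r^l.\tag{3.1}$$
Hence $A$ has zero capacity, and Caccioppoli inequalities extend across it. Adding the Sobolev inequalities of the sheets gives one on $B_r(a)$.

Suppose $v\ge0$ is bounded or has finite energy, and $\Delta v\ge-C_0v$ off $A$. Moser iteration gives, for small $r$ and every $t>0$,
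$$\sup_{B_r(a)}v\le C_t\Big(r^{-n}\int_{B_{2r}(a)}v^t\Big)^{1/t}.\tag{3.2}$$
The usual variant with a bounded right-hand side also holds.

**Theorem 3.1.** *Suppose that, for all open $V\subset O$ and all $\lambda$, every bounded solution of $\Delta u=\lambda^2u$ on $V\setminus A$ has gradient locally bounded in $V$. Then $O$ is locally Alexandrov.*

*Proof.* Work in a small ball $B=B_R(p)$ with $p\in U$. Let $D=\bar B_s(p)$, where $B_{3s}(p)\subset U$.

(Step 1.) We show that $\Delta d_p$ is bounded above off $A$, uniformly on compact subsets of $B\setminus D$.

Let $u$ minimize $\int|\nabla u|^2+\lambda^2u^2$ among functions in $H_0^1(B)$ equal to $1$ on $D$. Then $0<u\le1$ off $A$. Moreover, $u$ is locally bounded away from zero near $A$. Indeed, Caccioppoli's inequality puts $\log u$ in BMO on each sheet. So a negative power of $u$ is integrable, and (3.2) applies to $(u+\delta)^{-1}$ uniformly in $\delta>0$.

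Put $F=-\lambda^{-1}\log u$ and $\Psi=\Delta F=\lambda(|\nabla F|^2-1)$. By hypothesis $\Psi$ is locally bounded. Bochner's inequality
$$\frac1{2\lambda}\Delta\Psi-\langle\nabla F,\nabla\Psi\rangle\ge\frac{\Psi^2}n-C\Big(1+\frac\Psi\lambda\Big)$$
therefore extends across $A$. Test it with $\Psi_+^k\chi^{2k+4}$, where $\chi$ is a Lipschitz cutoff in $B\setminus D$, and put $G=\chi^2\Psi_+$. After integration by parts, the leading contribution of the drift is $\frac1{k+1}\int G^{k+2}$, which is absorbed if $k\ge2n$. Since $\chi|\nabla F|\le1+\sqrt G$, we obtain for $\lambda\ge k\ge2n$
$$\int G^{k+2}\le C_\chi\int\big(G^k+G^{k+3/2}\big).$$
Thus $\|G\|_{k+2}$ is bounded independently of $k$ and $\lambda$.

Comparison with $e^{-2\lambda d_D}-e^{-2\lambda s}$ gives $F\le2d_D+o(1)$ near $D$. As $\lambda\to\infty$, the functions $F$ therefore converge locally uniformly off $A\cup D$. The limit satisfies $|\nabla F_\infty|\le1$ and $\Delta F_\infty\le C_\chi\chi^{-2}$, and (S2) gives $F_\infty\le d_D$.

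Testing the equation with $u(e^{2(1-\delta)\lambda d_D}-1)$ gives Agmon's estimate $\int u^2e^{2(1-\delta)\lambda d_D}\le C/\delta$. Hence $F_\infty=d_D$, which proves the claim.

(Step 2.) We show that almost every point of $B_{R/2}(p)$ is joined to $p$ only by geodesics in $U$.

Almost every point has a unique direction to $p$. Let $E_i$ consist of such points whose geodesic to $p$ first meets $A$ after a length in $(ir,(i+1)r]$. Sliding $E_i$ toward $p$ by $ir$ puts it in $\{d_A\le r\}$. By Step 1, (F3) and (3.1), $\mathrm{Vol}\,E_i\le C_0r^2$. There are $O(1/r)$ indices, and $r$ is arbitrary.

(Step 3.) By (F2), nearby distance functions satisfy comparison along every geodesic in $U$. For almost every nearby quadruple, the three geodesics from the first point lie in $U$. Their comparison angles are then bounded by their angles, whose sum is at most $2\pi$. By continuity, the four-point comparison holds for all nearby quadruples. ∎

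**Corollary 3.2.** *If $l\le n-3$, then $O$ is locally Alexandrov.*

*Proof.* Let $u$ be a bounded solution, $\beta=1-1/n$, and $v=(1+|\nabla u|^2)^{\beta/2}$. The refined Kato inequality
$$|\mathrm{Hess}\,u|^2\ge(1+\tfrac1n)\big|\nabla|\nabla u|\big|^2-C(\Delta u)^2$$
and (2.1) give $\Delta v\ge-C_0v$ off $A$. The interior estimate gives $v\le C_0d_A^{-\beta}$.

Choose a ball $B$ centered on $A$ so small that $Q(\varphi)=\int|\nabla\varphi|^2-C_0\varphi^2$ is coercive on $H^1_0(2B)$. Let $\varphi_s$ minimize $Q$ subject to $\varphi\ge1$ on $B\cap\{d_A<2s\}$. It is a nonnegative supersolution, and $Q(\varphi_s)\le C_0s$ by (3.1).

The Dirichlet solution $\psi$ of $-\Delta\psi-C_0\psi=1$ is bounded. The variational inequality therefore gives
$$\int\varphi_s=Q(\varphi_s,\psi)\le\|\psi\|_\infty Q(\varphi_s)\le C_0s.$$
The function $(v-C_0s^{-\beta}\varphi_s)_+$, set equal to zero where $d_A<s$, is a bounded subsolution in $B$. Apply (3.2) with $t=1$ and let $s\to0$. Since $v$ is integrable and $s^{-\beta}\varphi_s\to0$ in $L^1$, the function $v$ is locally bounded. Theorem 3.1 applies. ∎

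## 4. Gluing of Wedges

Suppose $A$ satisfies (S1). A *blow-up at $a_0\in A$* is a limit obtained by rescaling by $r_j^{-1}\to\infty$ about points $a_j\in A$ with $a_j\to a_0$. It is a presentation $f:\coprod T_i\to Z$, together with a closed limit set $A_\infty$ satisfying (S1) at all radii. If $A$ is a seam, then $Z\setminus A_\infty$ is locally Alexandrov without boundary, by (F1).

**Lemma 4.1.** *A dense set of points $a_0\in A$, called uniform points, has the following properties.*

1. *In every blow-up at $a_0$, $T_i$ is isometric to $T_{x_i(a_0)}X$ and $x_i(A_\infty)$ lies in its spine.*
2. *If some $T_i$ has an $l$-dimensional spine, then a neighborhood of $a_0$ in $A$ embeds bi-Lipschitz in $\mathbb R^l$.*

*Proof.* The maps $a\mapsto(X,x_i(a),r^{-1}d)$ are continuous and converge pointwise as $r\to0$. By Baire's theorem, their points of uniform convergence form a residual set. At such a point each $x_i(b)$, $b\in A_\infty$, is an apex of $T_i$. This proves (1).

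Let $z$ be the distance map of an $(l,\delta)$-strainer at $x_i(a_0)$. For small $\delta$, every blow-up of $z$ is within $1/10$, on the unit ball, of orthonormal coordinates along the spine. This follows by letting $\delta\to0$ and using the splitting theorem. Blowing up at the distance between two points of $A$ now shows that $z\circ x_i$ is bi-Lipschitz near $a_0$. ∎

For a partition $I\sqcup J$ of the sheets, the *interface* is $f(X_I)\cap f(X_J)$, where $X_I=\bigcup_{i\in I}X_i$. Interfaces converge under blow-up, since a short path from one side to the other must cross them.

**Lemma 4.2.** *Let $f:\coprod T_i\to Z$ be a presentation by wedges, with $T_1$ sharp. Let $A\ne\emptyset$ be closed and satisfy (S1) at all radii, with $x_i(A)$ in the spine of $T_i$. Suppose $Z\setminus A$ is locally Alexandrov without boundary, and let $P$ be its completion in the length metric.*

1. *$P$ is glued from the $T_i$ by finitely many isometries between parts of their boundaries. For $b\in A$, the functions $|x-x_i(b)|$ descend to $P$.*
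2. *A component of $P$ containing a sharp wedge has the form $L\times C(\Sigma)$, where $L$ is the affine span of the lifts of $A$. It is nonnegatively curved unless $\dim L=n-2$ and $\Sigma$ is a circle longer than $2\pi$.*
3. *If an interface is not contained in $A$, then it has a point with $d_A\ge4c$ in every ball $B_{1/2}(b)$, $b\in A$. Here $c$ depends only on the wedges and the constants in (S1).*

*Proof.* The *faces* of a sharp wedge are its two open half-hyperplanes. A half-space has one face, its boundary.

Suppose distinct points $x\in F$ and $x'\in F'$ of faces have the same image outside $A$. Two half-balls already supply the Euclidean volume. By Bishop rigidity, $Z$ is Euclidean near that image and there is no third preimage. Thus $f=f\circ g$ near $x$ in $F$, for an affine isometry $g$.

This identity continues along $F\cap g^{-1}F'$ as long as we avoid the lifts of $A$. Fixed points of $g$ do not obstruct it: either they do not separate, or $g$ is a reflection and the identity holds on both sides. Call a maximal domain so obtained a *tile*. Distinct tiles are disjoint.

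The tiles are dense in the faces. Locally off $A$, volume comparison covers the preimage of an $r$-ball by boundedly many $2r$-balls. So the preimage of the image of the sharp edges is $\mathcal H^{n-1}$-null. If the tiles were not dense, an open part of a face would be unglued, and $Z\setminus A$ would have boundary.

We claim that there are finitely many tiles, and that the closure of each contains all lifts of $A$ in its wedge. By (S1), a lift in the closure of a tile is sent by $g$ to the lift of the same point. There are three cases.

* If exactly one of $F,F'$ is a half-hyperplane, that whole face is a tile. The claim follows for it and for its partner.
* If both are hyperplanes, the tile is a component of $F\setminus x_i(A)$. The set $x_i(A)$ is bi-Lipschitz to a closed subset of $\mathbb R^{n-2}$. By Alexander duality there are at most two components, and each has all of $x_i(A)$ in its closure.
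* If neither is a hyperplane, the tile is $F\cap H$ for a half-space $H=g^{-1}F'$. The claim is clear unless the wall $\partial H$ meets $F$. In that case, take tiles approaching a wall point from outside $H$. Their half-spaces converge to the complement of $H$, so these tiles overlap and hence coincide. Thus $F$ has exactly two tiles, with a common wall. A lift $x_i(b)$ lies in the closure of one of them. Its image is a lift, hence lies on an edge. So $x_i(b)$ lies on the wall, and in both closures.

Remove from $Z$ the images of edges, tile boundaries and fixed sets. They form a closed $\mathcal H^{n-1}$-null set, so by (F1) the completion of the remainder is still $P$. This completion is the space glued along the tiles, which proves (1).

In a component containing a sharp wedge, the sets $x_i(A)$ are congruent and lie in $(n-2)$-planes. So all its tiles are cones about every lift. The gluing is invariant under the corresponding dilations, and hence under translations along $L$. This gives $L\times C(\Sigma)$ with $\Sigma$ compact and connected. If $\dim\Sigma\ge2$, then $\Sigma$ has curvature $\ge1$ locally, hence globally. Otherwise it is a circle. This proves (2).

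In (3), some tile joins the two sides of the partition. If it is a half-hyperplane, the conclusion is clear. If it is a component of $F\setminus x_i(A)$, then either $x_i(A)$ is porous and does not separate, or it is a bi-Lipschitz copy of $\mathbb R^{n-2}$. In the latter case both sides contain balls of definite size, by compactness of such embeddings.

In the remaining case $\dim L<n-2$, and the component is an Alexandrov cone. The relative isoperimetric inequality gives the interface a definite area in $B_{1/2}(b)$, while its part within distance $s$ of $L$ has area at most $Cs$. In all cases, (S1) converts distance from the lifts into distance from $A$. ∎

We now begin the proof of Theorem 2.2, which ends in Section 6. Fix $m$. We use downward induction on a lower bound $k$ for
$$\sum_i\dim\operatorname{spine}(T_{x_i(a)}X),\qquad a\in A.$$
For $k=mn$ there is nothing to prove.

Replace $A$ by the set where $O$ is not locally Alexandrov. This is again a seam, since (S3) implies $\dim A\le n-2$. Suppose it is nonempty, and fix a uniform point $a_0$. By Lemma 4.1 and Corollary 3.2, all $T_i$ are wedges. By (S3), $T_1$ is sharp, so (3.1) holds near $a_0$ with $l=n-2$.

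**Lemma 4.3.**

1. *For $a\in A$ near $a_0$ and small $r$, every interface has a point in $B_r(a)$ with $d_A\ge cr$.*
2. *Every blow-up at $a_0$ equals the space $P=L\times C(\Sigma)$ of Lemma 4.2.*
3. *$\Theta\le1$ everywhere on $A$. In particular these blow-ups are nonnegatively curved.*

*Proof.* (1) Let $D(a,r)$ be the supremum of $d_A/r$ over the interface in $B_r(a)$. By Lemma 4.2(3) and compactness, $D\ge c$ implies $D\ge2c$ for $(a,r)$ near $(a_0,0)$. Since $D(a,2r)\ge D(a,r)/2$, the bound $D\ge c$ propagates to larger radii.

By (S2), the interface has points $y\notin A$ arbitrarily close to $a$. If $b\in A$ is nearest to $y$, then $D(b,2d_A(y))\ge1/2$. Propagate from there and let $y\to a$.

(2) By (1), $P$ is connected. We must exclude shorter paths along $A_\infty$. Put $\ell(a,b)=|x_1(a)x_1(b)|$ and $\delta_b(y)=d(f^{-1}b,f^{-1}y)$, and write $t=d_A(y)$. As the points tend to $a_0$, Lemma 4.2(1) gives
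$$|x_i(b)x_i(b')|=(1+o(1))\,\ell(b,b'),\qquad\delta_b(y')\le\delta_b(y)+|yy'|+o(t).$$
The second estimate holds when $|yy'|\le t/10$ and $|by|=O(t)$.

Fix $\eta>0$ and $a\in A$, and define
$$\psi(y)=\min_{b\in A}\big[\ell(a,b)+(1+\eta)\delta_b(y)\big].$$
Comparing with a point of $A$ nearest to $y$, and using the first estimate, shows that a minimizer has $|by|\le Ct/\eta$.

Divide a path in $U$ from near $a$ to $y$ into steps of length $d_A/10$. Summing the second estimate and using (S2) gives $\psi(y)\le(1+\eta+o(1))|ay|$. Also $\delta_a(y)\le(1+o(1))\psi(y)$. As $\eta$ is arbitrary, distances from points of $A_\infty$ agree in $Z$ and $P$. A geodesic of $Z$ either meets $A_\infty$ or lifts to $P$, so $Z=P$.

(3) Suppose $\Theta(a_0)>1$. Then every blow-up has $\dim L=n-2$ and cone angle greater than $2\pi$, which forces $A_\infty=L$.

Let $z$ be the chart from Lemma 4.1 for the first sheet. Its image $z(x_1(A))$ contains a neighborhood of $z(x_1(a_0))$. Otherwise, take small balls in the complement that touch the image, and blow up at the touching points at the scale of the radii. The image would come within one fifth of a radius of the centers.

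Hence $\{\Theta>1\}$ has positive $\mathcal H^{n-2}$-measure in $A$, contrary to (S3). So $\Theta\le1$ at all uniform points, and everywhere by lower semicontinuity. ∎

The next lemma is the only use of the induction hypothesis.

**Lemma 4.4.** *Let $Z$ be a tangent cone of $Y$ at a fixed $a\in A$ near $a_0$. The completion $\hat Z$ of $Z\setminus A_\infty$ is nonnegatively curved, and the natural 1-Lipschitz map $\hat Z\to Z$ is bijective.*

*Proof.* Lemma 4.3(1) passes to the limit, so all lifts of a point of $A_\infty$ are identified in $\hat Z$. This gives bijectivity. By Lemma 4.3(3) and semicontinuity of densities, $A_\infty$ is a seam in $\hat Z$.

Let $A'\subset A_\infty$ consist of the points all of whose lifts lie in the spines. At the other points of $A_\infty$, the sum of the spine dimensions exceeds $k$. By induction, $\hat Z\setminus A'$ is locally Alexandrov.

If some spine has dimension at most $n-3$, Corollary 3.2 removes $A'$. Otherwise apply Lemma 4.2 to $A'$, using $\Theta(a)\le1$. ∎

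## 5. Transversal Geodesics

Here we assume $\Theta(a_0)=1$. Every blow-up at $a_0$ is then $\mathbb R^n$. The first sheet converges to a sharp convex wedge $W\subset\mathbb R^n$, whose edge $E$ contains $A_\infty$.

**Proposition 5.1.** *Let $Y_j\to\mathbb R^n$ be a blow-up sequence at $a_0$. Let $p_0,q_0\notin E$ satisfy $q_0-p_0\in\operatorname{int}W$. There is $\epsilon>0$ such that, for large $j$, every $p\in Y_j$ within $\epsilon$ of $p_0$ and almost every $q\in Y_j$ within $\epsilon$ of $q_0$ are joined only by geodesics missing $A$.*

*Proof.* This is clear if $[p_0q_0]$ misses $E$. Otherwise $q_0\in\operatorname{int}W$. Take $\epsilon$ small, and measure distances in $Y_j$. Consider geodesics $\gamma=[pq]$ with $\gamma(0)=a\in A$. We prove each assertion along arbitrary sequences with $j\to\infty$, which gives uniformity for large $j$.

(Step 1.) After $a$, the geodesic lies in the first sheet, at distance at least $ct$ from its boundary at time $t$.

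By (F1), this is true starting from the last point $b$ of $\gamma$ in $f(\partial X)$. Both $a$ and $b$ converge to the point where the limit segment crosses $E$. If $a\ne b$, blow up about $a$ at scale $|ab|$. We get a ray from the origin that passes through a nonzero point of $\partial W$ and then enters $\operatorname{int}W$. This is impossible.

Thus, at every small scale, $\gamma$ converges to a line $\mathbb Re$ with $e$ uniformly inside $W$. In particular,
$$d_A(\gamma(t))\ge c|t|\quad\text{for small }|t|.\tag{5.1}$$
After subtracting constants, $d_p$ and $d_q$ converge to $\pm\langle e,\cdot\rangle$, since the limits are 1-Lipschitz with unit slope along this line.

(Step 2.) Call $y$ a *side point* if $t=|ay|\to0$ and, at scale $t$, it converges to some $\xi\in\operatorname{int}W\setminus(E+\mathbb Re)$. We claim that every $[yp]$ misses $A$ and every $[yq]$ misses $f(\partial X)$.

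Suppose one of them meets the forbidden set at distance $s$ from $a$. If $s=O(t)$, look at scale $t$. The two geodesics converge to $\xi-\mathbb R_+e$ and $\xi+\mathbb R_+e$. The first misses $E$ and the second stays in $\operatorname{int}W$.

If $s/t\to\infty$, look at scale $s$. The geodesic converges to a part of the limit of $\gamma$, and meets the limit of the forbidden set only at the origin. Both cases are contradictory.

(Step 3.) The excess $h=d_p+d_q-|pq|$ satisfies $h(y)\le Ct^2$ at side points.

Let $\sigma$ be a geodesic of the first sheet from $x_1(a)$ to $y$. Its points other than $a$ are also side points. Indeed, contraction along geodesics toward $x_1(a)$ induces a noncontracting map between the unit balls of the blow-ups at any two scales. Both balls are the same compact space, so this map is an isometry. It preserves the edge and matches the directions of $\gamma$ and $\sigma$.

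By Step 2 and (F2), $h\circ\sigma$ is $C$-concave. It vanishes at $0$, so it suffices to show that its derivative there vanishes.

Fix $j$ and take a tangent cone $Z$ at $a$. By (5.1), the limit line $\gamma_\infty$ meets $A_\infty$ only at the base point. It is therefore also a line in $\hat Z$. By Lemma 4.4 and the splitting theorem, for every $x$,
$$d_{\hat Z}(x,\gamma_\infty(R))+d_{\hat Z}(x,\gamma_\infty(-R))-2R\longrightarrow0.$$
Since $d_Z\le d_{\hat Z}$, the triangle inequality gives $h(\sigma(s))=o(s)$.

(Step 4.) Let $[pq']$ be a second such geodesic, through $a'\in A$ and with excess $h'$. Suppose $|aa'|\le t\to0$.

At scale $t$ both geodesics converge to gradient lines of the limit of $d_p$, so they are parallel. Hence some ball of radius $ct$, at distance comparable to $t$ from $a$, consists of side points for both. On it $0\le h,h'\le Ct^2$ and $\Delta h,\Delta h'\le C$.

As in the Cheeger–Colding excess estimate, Caccioppoli's inequality bounds the mean of $|\nabla h|^2+|\nabla h'|^2$ on the half-sized ball by $Ct^2$. At some regular point there, the directions to $q$ and $q'$ thus differ by at most $Ct$. These geodesics lie in the first sheet, by Step 2. Hinge comparison in $X$ gives
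$$|qq'|\le C\big(t+\big||aq|-|a'q'|\big|\big).$$
So $q$ is a locally Lipschitz function of $(a,|aq|)\in A\times\mathbb R$. This set has dimension at most $n-1$, and the endpoints $q$ form a null set. ∎

## 6. The Gradient Bound

We return to the general case $\Theta(a_0)\le1$ and verify the hypothesis of Theorem 3.1 near $a_0$.

By Lemma 4.3(1), the sheets are linked at every scale through Alexandrov balls of comparable size. Their Poincaré inequalities therefore combine to a weak Poincaré inequality on balls centered on $A$, for functions in $W^{1,1}_{loc}(U)$.

Let $u$ be a bounded solution of $\Delta u=\lambda^2u$ off $A$, and let $w=(1+|\nabla u|^2)^{1/2}$. We consider only radii so small that $u$ is defined on $B_{\sqrt r}(a)\setminus A$ and $|\Delta u|\le r^{-1/4}$ there. Fix $p=2-\frac1{n+1}$ and a large constant $K$. With averages taken over $B_{Kr}(a)$, put
$$M(a,r)=\operatorname{avg}w,\qquad h(a,r)=r\big(\operatorname{avg}|\mathrm{Hess}\,u|^p\big)^{1/p}+r^{1/2}M(a,r).$$

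**Lemma 6.1.** *Given $\gamma>0$, for $a$ close enough to $a_0$ and small $r$,*
$$w\le C_\gamma M(a,r)(r/d_A)^\gamma\quad\text{on }B_{10r}(a).$$

*Proof.* For a suitable fixed $s$, for $b\in A$ near $a_0$ and for small $t$,
$$\operatorname{osc}_{B_{st}(b)}u\le s^{1-\gamma}\big(\operatorname{osc}_{B_t(b)}u+t^{3/2}\big).$$
To see this, divide by the bracket and blow up. The limit is bounded and harmonic off $A_\infty$. It is hence harmonic on the Alexandrov space $Z$, and $C$-Lipschitz on $B_{1/2}$. By (3.2), the normalized oscillation on $B_s$ is at most $Cs+o(1)$. Choose $s$ with $Cs<s^{1-\gamma}$.

Iterate this estimate and apply the interior gradient estimate. The initial oscillation is at most $CrM(a,r)$, by (3.2) and the Poincaré inequality. ∎

By (2.1), the root mean square of $\mathrm{Hess}\,u$ on a ball of radius $d_A/2$ is consequently at most $C_0d_A^{-1-\gamma}$. For small $\gamma$, both $|\mathrm{Hess}\,u|^p$ and $w|\mathrm{Hess}\,u|$ are integrable across $A$.

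Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. The following estimate is immediate with a large constant. We need it with a small one.

**Lemma 6.2.** *Given $\epsilon>0$ and $N$, the following holds for $a$ close enough to $a_0$ and small $r$. If $\zeta=\chi(d_a/r)\prod_l(1-\chi(d_{b_l}/r))$ with at most $N$ points $b_l\in A$, then*
$$\int\mathrm{Hess}\,u(\nabla u,\nabla\zeta)\le\epsilon\,r^{n-2}M(a,r)h(a,r).$$

*Proof.* Take a sequence of counterexamples and blow up, obtaining $Z=L\times C(\Sigma)$. Normalize
$$u_j=\frac{u-\mathrm{const}}{r_jM},\quad h_j=\frac hM,\quad S_j=\frac{\mathrm{Hess}\,u_j}{h_j},\quad v_j=\frac{|\nabla u_j|^2}{2h_j}-\mathrm{const}.$$
On $B_{10}$, the tensors $S_j$ are bounded in $L^p$. By Lemma 6.1, $dv_j=S_j(\nabla u_j,\cdot)$ is bounded in $L^q$ for some $q>3/2$. Since $h_j\ge r_j^{1/2}$, we have $\operatorname{tr}S_j\to0$, and $\Delta v_j\ge-o(1)$ locally off $L$. We will show
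$$\limsup\int\langle\nabla v_j,\nabla\zeta_j\rangle\le0.\tag{6.1}$$

If $\dim L\le n-3$, split $\zeta_j$ using a cutoff at distance $s$ from $L$. The outer part contributes at most $o(1)$. By Hölder's inequality, the inner part contributes at most $Cs^{2-3/q}$ in the limit. Letting $s\to0$ gives (6.1).

Now let $\dim L=n-2$, so that $Z\setminus L$ is flat. In strainer coordinates off $L$, take weak limits $S\in L^p$ and $v\in W^{1,q}$. The gradients of $\zeta_j$ converge strongly there, by semiconcavity of the distance functions. It thus suffices to prove that $v$ is subharmonic across $L$.

If $h_j\not\to0$, then $v$ is, up to a constant, a nonnegative multiple of $|\nabla u_\infty|^2$ with $u_\infty$ harmonic on $Z$. Bochner's inequality on $Z$ applies.

So assume $h_j\to0$. Then $\nabla u_\infty$ is a parallel field $\nu$ off $L$, with $dv=S(\nu,\cdot)$ and $\operatorname{tr}S=0$. Define the distribution
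$$\Lambda=\mathrm{Hess}\,v-\partial_\nu S,\qquad\text{so that}\quad\operatorname{tr}\Lambda=\Delta v.$$

(Step 1.) We derive an inequality along geodesics. Consider pairs $y,x\notin L$ of two kinds: pairs in a small flat ball off $L$, and, if $Z=\mathbb R^n$, pairs with $x-y\in\operatorname{int}W$. Put $\xi=x-y$.

Almost all nearby geodesics $\sigma:[0,1]\to Y_j$ miss $A$, by Proposition 5.1 for the second kind. By (F2), $\rho=d_y^2/2$ is $(1+O(r_j^2))$-concave near $x$. By (F4),
$$\langle\nabla u_j,\nabla\rho\rangle(x)=u_j(x)-u_j(y)+h_jg_j(x,y),\qquad g_j=\int_0^1\tau\,S_j(\sigma',\sigma')\,d\tau.$$
Insert this in (2.2). The term $u_j(x)-u_j(y)$ cancels the right side up to $O(r_j^2)=o(h_j)$, leaving
$$\int\varphi\,dv_j(\nabla\rho)+\int g_j\operatorname{div}(\varphi\nabla u_j)\ge-o(1).\tag{6.2}$$

The functions $g_j$ converge weakly in $L^p$ to $g=\int_0^1\tau S_{y+\tau\xi}(\xi,\xi)\,d\tau$. To check this for $\tau\ge1/2$, fix $y$. The maps $x\mapsto\sigma(\tau)$ converge to a homothety. By (F2) and (F3), they push volume forward to densities at most $\tau^{-n}+o(1)$. The limit density attains this bound on its support, so the densities converge strongly. The velocities converge off $L$, and thin tubes about $L$ contribute little by the $L^p$ bound. For $\tau\le1/2$, fix $x$ instead.

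Integrate (6.2) against nonnegative functions of $y$ and pass to the limit. In the sense of distributions in $(x,y)$,
$$0\le dv_x(\xi)-\partial^x_\nu g=\int_0^1\tau^2\Lambda_{y+\tau\xi}(\xi,\xi)\,d\tau.\tag{6.3}$$
The equality follows from $dv=S(\nu,\cdot)$ and $dv_x(\xi)=\int_0^1\frac d{d\tau}[\tau^2dv_{y+\tau\xi}(\xi)]\,d\tau$.

Test with $\delta^{-n-2}\psi(y)\phi(\xi/\delta)$, where $\psi,\phi\ge0$, and let $\delta\to0$. Pairs of the first kind give $\Lambda\ge0$ off $L$.

(Step 2.) Suppose $\nu$ is tangent to $L$. This is forced by holonomy if the cone angle is less than $2\pi$.

After mollifying along $L$, we may assume $F=|\partial_\nu S|\in L^p$. Then $\mathrm{Hess}\,v\ge-F$ off $L$. Put $t=d_L$ and average the angular component over circles about $L$. This gives $\partial_t\bar v\ge-t\bar F$.

Let $\eta_s(t)$ decrease from $1$ to $0$ on $[s,2s]$, with $|\eta_s'|\le C/s$. For Lipschitz $\zeta\ge0$,
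$$\int\langle\nabla v,\nabla(\zeta\eta_s)\rangle\le C\int_{\{t<2s\}}(|\nabla v|+F)\longrightarrow0.$$
The contribution of $\zeta(1-\eta_s)$ is nonpositive. So $v$ is subharmonic.

(Step 3.) Otherwise $Z=\mathbb R^n$, $L=E$, and $\Pi=L+\mathbb R\nu$ is a hyperplane.

Inequality (6.3) extends to all pairs with $\xi\in\operatorname{int}W$. No derivative falls on $y$. For the variable $x$, note that
$$\int|g(x,y)|\,dy\le C\int|S(z)|\,|x-z|^{1-n}dz.$$
The right side lies in $L^2_{loc}$ because $p>2n/(n+2)$. So the error from cutting off near $L$ tends to zero.

Consequently $\Lambda(e,e)\ge0$ across $L$ for every $e\in\operatorname{int}W$. The tensors $e\otimes e$ span the symmetric tensors, so $\Lambda$ is a measure.

For $\xi$ tangent to $\Pi$, we have $\Lambda(\xi,\cdot)=\partial_\xi dv-\partial_\nu S(\xi,\cdot)$. This is a sum of derivatives of integrable functions along $\Pi$. Testing with cutoffs concentrating on $\Pi$ shows that it gives no mass to $\Pi$.

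Thus $\Lambda$ restricted to $\Pi$ equals $\mu\,\mathbf n\otimes\mathbf n$, where $\mathbf n$ is the normal and $\mu$ is a signed measure. Choosing $e\in\operatorname{int}W\setminus\Pi$ shows $\mu\ge0$. Hence $\Lambda\ge0$ everywhere, and $\Delta v\ge0$. ∎

*End of the proof of Theorem 2.2.* Let $\varphi$ be a Lipschitz cutoff in the domain of $u$, supported near $a_0$. Put $r_k=2^{-k}$ and $\sigma=1/(2n)$, and take $\gamma<\sigma/4$. For $k$ beyond a fixed large index, define
$$H_k^2=\int\varphi^2|\mathrm{Hess}\,u|^2\min\Big(\frac{d_A}{r_k},\frac{r_k}{d_A}\Big)^{\sigma}+C_0r_k^\sigma,\qquad G_k=\sum_{j\le k}H_j,\qquad F_k=\sum_{j\le k}H_j^2.$$
Lemma 6.1 and (3.1) give $F_k\le C_04^{\gamma k}$. Summing geometric series gives
$$F_k\le C_0+C(n)\int_{\{d_A>3r_k\}}\varphi^2|\mathrm{Hess}\,u|^2+C(n)H_k^2.\tag{6.4}$$

Let $\{b_l\}$ be a maximal $r_k$-separated subset of $A$ near $\operatorname{supp}\varphi$. Since $\sigma p/(2-p)<2$, Hölder's inequality and (3.1) give, for $j\le k$,
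$$\varphi(b_l)^2h(b_l,r_j)^2\le Cr_j^{2-n}\int_{B_{Kr_j}(b_l)}\varphi^2|\mathrm{Hess}\,u|^2(d_A/r_j)^\sigma+C_0r_j^{1-2\gamma}.$$
A ball of radius $r_j$ contains at most $C(r_j/r_k)^{n-2}$ of the points $b_l$. Hence
$$\sum_lr_k^{n-2}\varphi(b_l)^2h(b_l,r_j)^2\le CH_j^2.$$
The Poincaré inequality gives $M(b_l,r_k)\le C_0+C\sum_{j\le k}h(b_l,r_j)$.

Put $\chi_l=\chi(d_{b_l}/r_k)$ and $\zeta_l=\chi_l\prod_{i<l}(1-\chi_i)$. Test (2.1) with $\varphi^2(1-\sum\zeta_l)$, which vanishes near $A$. The terms involving $\nabla\varphi$, and the errors from replacing $\varphi$ by $\varphi(b_l)$, are bounded because $w|\mathrm{Hess}\,u|$ is integrable. Lemma 6.2 and Cauchy–Schwarz yield
$$\int_{\{d_A>3r_k\}}\varphi^2|\mathrm{Hess}\,u|^2\le C_0+C\epsilon H_k(C_0+G_k).$$

Suppose $F_k\to\infty$. With $\epsilon$ small, (6.4) gives, for large $k$,
$$F_k\le\tfrac1{10}H_kG_k+N_0H_k^2,\qquad N_0=N_0(n)\ge1.$$
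Set $s_k=H_k/\sqrt{F_k}\le1$ and $t_k=G_k/\sqrt{F_k}$. Then either $s_kt_k\ge5$ or $s_k^2\ge1/(2N_0)$. If $t_k>5\sqrt{2N_0}$, the first inequality holds in either case, and
$$t_{k-1}=\frac{t_k-s_k}{\sqrt{1-s_k^2}}\ge t_k+s_k,\qquad\text{so}\quad t_{k-1}^2\ge t_k^2+10.$$
Iterating backward shows that this cannot happen for arbitrarily large $k$.

Thus eventually $s_k^2\ge1/(2N_0)$, that is, $F_k\ge F_{k-1}/(1-\frac1{2N_0})$. For $\gamma$ small in terms of $n$, this contradicts $F_k\le C_04^{\gamma k}$.

Therefore $\int\varphi^2|\mathrm{Hess}\,u|^2<\infty$. So $w$ has finite energy and satisfies $\Delta w\ge-Cw$, and (3.2) bounds it locally. The neighborhood of $a_0$ used here does not depend on $u$ or $\lambda$. Theorem 3.1 shows that it is locally Alexandrov, contradicting $a_0\in A$. ∎

## 7. Proof of the Main Results

Now let $f$ be a gluing map satisfying (G1) and (G2), and let $A\subset f(\partial X)$ be the closed set where $Y$ is not locally Alexandrov.

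**Lemma 7.1.** *Every open set meeting $A$ contains an open set meeting $A$ on which (S1) holds.*

*Proof.* Let $A_N$ consist of the points whose fibers are $1/N$-separated and satisfy (G2) with constant $N$ for $r<1/N$. By Baire's theorem, some $A_N$ is dense in a relatively open part of $A$ inside the given set.

Nearby points $a,b\in A_N$ have fibers at Hausdorff distance at most $N|ab|$. Locally these fibers therefore have the same cardinality and are listed by Lipschitz maps. Both the maps and the inclusion in (G2) extend to the closure. ∎

**Lemma 7.2.** *Suppose all preimages of $a$ have half-space tangent cones, and either $a\notin A$ or (S1) holds near $a$. Then the following hold near $a$.*

1. *A point outside $A$ has at most two preimages. If it has two, their neighborhoods in $\partial X$ are glued by a homeomorphism.*
2. *The self-gluing of each sheet is a continuous length-preserving involution $\tau_i$ of its boundary. Either $\tau_i$ is the identity or its fixed set is uniformly porous.*

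*Proof.* (1) Nearby boundary points have density close to $1/2$, which gives the first assertion. At a point with two preimages, $Y$ has density close to $1$ and is a manifold.

The map $f$ is injective near each of these preimages. Otherwise, take such points tending to $a$, and rescale at glued pairs extremely close to their preimages. The limit maps a half-space into $\mathbb R^n$, is locally isometric on the interior, and identifies two points. This is impossible.

So two embedded half-balls cover a neighborhood in a manifold. By invariance of domain their boundaries coincide.

(2) Continuity at non-fixed points follows from (1), and at fixed points from properness. Lengths are preserved by (G1). Hence $\tau=\tau_i$ is $(1+\delta)$-bi-Lipschitz in a strainer chart of $\partial X$, with $\delta$ small.

If $\tau\ne\mathrm{id}$, its non-fixed points are dense, by Newman's theorem [N]. If $\tau x\ne x$, then $\tau$ sends $2x-\tau x$ close to $2\tau x-x$, so the displacement approximately triples. Iterating, every small ball contains a point whose displacement is at least a fixed fraction of the radius. It therefore contains a comparable ball without fixed points. ∎

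*Proof of Theorem 1.2.* **Sufficiency.** We show that $Y$ is locally Alexandrov on any open set over which (G1)–(G4) hold. The globalization theorem [BGP] then finishes the proof.

If $\partial Y\neq\emptyset$, double $Y$ along it. Conditions (G1) and (G2) persist because the projection to $Y$ is 1-Lipschitz. Condition (G3) persists because the copies are joined along $F_X^\circ$, and (G4) persists by the bound $\pi$. Since $Y$ is the quotient of its double by an isometric involution, we may assume $F_X^\circ=\emptyset$.

Suppose $A\ne\emptyset$. By Lemmas 7.1 and 4.1, we may work near a uniform point $a_0$.

*Case 1: all $T_i$ are half-spaces.* If $m=1$, apply (F5) to $\tau_1$.

If $m\ge2$, then by (G3) each sheet is glued to the others along a set of positive area. This set is fixed by $\tau_i$, so $\tau_i=\mathrm{id}$. For $m=2$, the boundary points not glued to the other sheet form an open unglued set, which is empty. Again (F5) applies.

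For $m\ge3$ we have $\Theta>1$ on $A$, so (G4) gives $\mathcal H^{n-2}(A)=0$. The lifts of $A$ then do not disconnect the boundaries of the sheets. By (G3) and Lemma 7.2(1), two sheets are glued along their entire boundaries, and to no other sheet outside $A$. This violates (G3).

*Case 2: some $T_i$, say $T_1$, is not a half-space.* Near $a_0$, (S3) holds by uniformity and (G4), and $\mathcal H^{n-1}(A)=0$. We check (S2).

If $Y\setminus A$ had boundary, then $\mathcal H^{n-1}$-almost every boundary point would have exactly one preimage, with half-space tangent cone. Near one such preimage the unglued points would have positive area. Lemma 7.2(2) would give $F_X^\circ\ne\emptyset$.

Next, define a pseudometric $d'$ between interior points of the sheets using paths that miss $A$. Locally $d'\le d_X$, since $X^\circ$ is convex, so $d'$ extends to the boundary. It vanishes on fibers outside $A$.

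For every splitting of a fiber over $A$, (G3) provides points outside $A$ with preimages arbitrarily near both parts. So $d'$ vanishes on these fibers too. By the definition of the quotient metric, $d'$ agrees locally with $d_Y$.

Thus $A$ is a seam, and Theorem 2.2 applies. Each case contradicts $a_0\in A$.

**Necessity.** Let $X$ be compact and $Y\in\mathrm{Alex}^n(\kappa)$. Condition (G1) is Li's rigidity theorem [L]: a volume-preserving 1-Lipschitz surjection from $X$ onto such a $Y$ preserves lengths.

Volume comparison gives $\Theta(y)\le\theta(y)\le1$, so fibers are finite. The set $\partial Y$ lies in the Alexandrov boundary, where $\theta\le1/2$. This gives (G4). Each interface separates a neighborhood of $y$, so (F1) gives (G3).

If (G2) fails at $y$, there are $x_j\to x\in f^{-1}(y)$ and scales $t_j$ with $|f(x_j)y|\ll t_j\ll|x_jx|$. Choose an interior point joined to $x$ by a unique geodesic $\sigma$, and join $x_j$ to it by geodesics $\sigma_j\to\sigma$. Their images are local geodesics at positive times. At scale $t_j$ they converge to rays from the apex of $T_yY$, with directions $\xi$ and $\xi'$.

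These directions differ, because $\sigma(t_j)$ and $\sigma_j(t_j)$ are centers of disjoint interior balls of radius $ct_j$. Given $\delta>0$, choose $q$ joined to $y$ by a unique geodesic with direction close enough to $\xi'$. Semiconcavity gives, for small $t\ge t_j$,
$$d_q(f\sigma_j(t))\le d_q(f(x_j))-(1-\delta)t+C_qt^2.$$
The same inequality holds for $\sigma$ in the limit, so the direction to $q$ is also close to $\xi$. For small $\delta$ this is a contradiction. ∎

*Proof of Corollary 1.3.* Volume comparison in $T_yY$ gives $\Theta\le1$, so fibers are finite.

If (G2) failed, there would be $x_j$ with $s_j=|f(x_j)y|\to0$ and $s_j\ll d(x_j,f^{-1}(y))$. The ball $B_{s_j}(x_j)$ contains an interior ball of radius $cs_j$. Its image survives at scale $s_j$ and is missed by $f_\infty$. So (G2) holds.

Suppose $A\ne\emptyset$. Choose a uniform point $a_0$ as before. By the same Baire argument, we may assume that all blow-ups at $a_0$ are cones in $\mathrm{Alex}^n(0)$. Conditions (G3) and (G4) hold off $A$, as in the proof of necessity. We verify them on $A$ near $a_0$.

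Among cones with a uniform lower volume bound, those with boundary and those without form disjoint compact families. By continuity in the center and radius, all small rescalings about points of $A$ near $a_0$ are close to the same family.

If it is the family with boundary, then $\Theta\le1/2$ on $A$ near $a_0$. Otherwise $\partial Y$ misses a neighborhood of $a_0$, since points of $f(F_X^\circ)$ would survive as boundary points at the scale of their distance from $A$. This proves (G4).

For (G3), suppose first that some $x_i(A)$ is uniformly porous in $\partial X$. Then $A_\infty$ is $\mathcal H^{n-1}$-null in each tangent cone, so it does not separate the cone. Every interface therefore has points outside $A$ arbitrarily near a given $a\in A$, and it has positive area near those points.

Otherwise, Lemmas 4.1 and 7.2 show that all $T_i$ are half-spaces and all $\tau_i$ are the identity. Then $m\le2$, and there is nothing to check if $m=1$. If $m=2$, then $\Theta(a_0)=1$, so $\partial Y$ is absent and the two boundaries are glued entirely.

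Thus (G1)–(G4) hold near $a_0$. The local form of Theorem 1.2 proved above contradicts $a_0\in A$. ∎
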